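\documentclass{amsart}
\title{The Balmer Spectrum of Artin Motivic Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[all]{xy}

\subjclass[2020]{14F42, 18G80, 55P91, 12D15}
\keywords{Stable motivic homotopy theory, tensor triangular geometry, orderings, permutation modules}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cone}{\operatorname{cone}}
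\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Frat}{\operatorname{Frat}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\et}{\textup{\'et}}

\begin{document}

\begin{abstract}
Let $F$ be a field and $p$ a prime different from its characteristic. We determine the Balmer spectrum of the $p$-local category of compact motivic spectra generated by the finite separable extensions of $F$, and we prove a nilpotence theorem for this category. The spectrum consists of a chromatic chain for the algebraic closure, a chromatic chain for each ordering of $F$, and those points of the spectrum of Artin motives which belong to infinite subgroups of the absolute Galois group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper classifies the thick tensor ideals of \emph{Artin motivic spectra} over an arbitrary field $F$. These are the objects of the thick subcategory $\A(F)$ of the stable motivic homotopy category $\SH(F)$ generated by the finite separable extensions of $F$. We localize at a prime $p\neq\operatorname{char}F$. The answer combines chromatic heights, the orderings of $F$, and the modular representation theory of the absolute Galois group $G$. Although $\A(F)$ is generated by the images of finite $G$-sets, it turns out to have thick ideals which do not come from finite $G$-spectra.

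The problem belongs to Balmer's program of computing the spectrum $\Spc(\SH(F)^c)$ \cite{Ba10}. Thornton \cite{Th} found the homogeneous primes of Milnor-Witt $K$-theory, Heller and Ormsby \cite{HO3} lifted each of them to a triangular prime, and further primes were constructed by Joachimi \cite{Jo} and by Du and Vishik \cite{DV}. These are lower bounds. Complete answers over general fields have been obtained after replacing the sphere by motivic cohomology: Balmer and Gallauer treated Artin motives \cite{BG1,BG2}, and Schemeil and Sparks recently treated Artin--Tate motives modulo $p$ \cite{SS}. For the sphere itself, $\Spc(\A(F))$ was known, as far as we are aware, only when $G$ is finite. In that case $\A(F)$ is the category of finite spectra or of finite $C_2$-spectra, and one applies \cite{HS} or \cite{BS}. We settle all remaining cases, including finite fields and $\Q$. We do not treat Tate twists, so the full problem for $\SH(F)^c$ remains open.

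Our plan is the one Thornton uses for Milnor-Witt $K$-theory. He cuts the spectrum into two pieces, shows that a prime which does not contain all symbols determines an ordering and so comes from a real closure, and then glues. Here, too, a prime determines a field from which it comes. This field is separably closed, real closed, or has an infinite pro-$p$ Galois group. The third case is new. It accounts for a piece of the spectrum on which $[-1]$ is nilpotent, and we show that on this piece the sphere cannot be distinguished from motivic cohomology.

Several other ideas are borrowed. That high slices are \'etale local is the theme of \cite{BEO}. Self-maps are obtained by taking powers, as in \cite{HS}, and surjectivity is deduced from nilpotence by the argument of \cite{Ba18}. The cycles in Lemma \ref{lem:cycles} are modeled on maps used by Miller \cite{Mi}.

\subsection*{Outline of the paper}

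Section \ref{sec:artin} recalls what we need about motivic spectra and permutation modules, and states the two main theorems. Section \ref{sec:spec} proves them. After an estimate on slices in subsection \ref{subsec:slices}, we compute the two pieces of the spectrum in subsections \ref{subsec:closed} and \ref{subsec:supp} and assemble them in subsection \ref{subsec:all}.

\section{Artin Motivic Spectra}\label{sec:artin}

From now on all categories are localized at $p$. Purely inseparable extensions then induce equivalences on $\SH$ \cite{EK}, so we may pass to perfect closures without comment. We write $G_L$ for the absolute Galois group of a field $L$, $G=G_F$, and $\rho=[-1]:\one\to\mathbb{G}_m$.

\begin{dfn}
The category $\A(F)$ is the thick subcategory of $\SH(F)$ generated by the suspension spectra $E_+$ of the finite separable extensions $E/F$.
\end{dfn}

This is a rigid tensor triangulated category.\footnote{We use the basic theory of \cite{Ba05,Ba10}. The support of $X$ is the set of primes not containing $X$, and $P\leadsto Q$ means that $Q$ is in the closure of $P$. A map between invertible objects \emph{vanishes} at $P$ if its cone is not in $P$, and it is nilpotent exactly when it vanishes everywhere. For any map $f$, the objects $X$ with $f^{\otimes n}\otimes X=0$ for some $n$ form a thick ideal; we say that $f$ is \emph{nilpotent on} them. Compactness arguments refer to the constructible topology.} The functor $F\mapsto\A(F)$ preserves filtered colimits, and $\Spc$ turns these into limits \cite{Ga}. We refer to this as \emph{continuity}. For $E/F$ finite separable, base change has a two-sided adjoint $\tr_{E/F}$, and the image of $\Spc(\A(E))\to\Spc(\A(F))$ is $\supp(E_+)$ \cite{Ba18}.

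Let $\Sp^\Gamma$ denote finite genuine $\Gamma$-spectra. For every finite quotient $\Gamma$ of $G$ there is a tensor functor $\Sp^\Gamma\to\A(F)$ sending orbits to the corresponding fields. It is compatible with base change and with norms \cite{HO1}, \cite[\S10]{BH}. Thus $\A(F)$ contains representation spheres $S^V$ and Euler classes $a_V:\one\to S^V$.

\begin{lem}[Levine \cite{Le2}; Wilson--\O stv\ae r \cite{WO}; Heller--Ormsby \cite{HO2}]\label{lem:closed}
If $F$ is algebraically closed, then $\Sp\simeq\A(F)$. If $F$ is real closed, then $\Sp^{C_2}\simeq\A(F)$.
\end{lem}

Let $X_F$ be the space of orderings of $F$ with the Harrison topology, and let $F_\alpha$ be the real closure at $\alpha$. Put $X_F^*=X_F\amalg\{*\}$ and $F_*=\overline F$. Define $r_\alpha:\A(F)\to\Sp$ to be base change to $F_\alpha$, followed by geometric $C_2$-fixed points when $\alpha\neq *$.

Bachmann \cite{Bac} identifies $\SH(F)[\rho^{-1}]$ with sheaves of spectra on $X_F$. The stalk at $\alpha$ kills $F(\sqrt{-1})_+$, so it restricts to $r_\alpha$. Hence, for $X\in\A(F)$, the chromatic type of $r_\alpha X$ is locally constant in $\alpha$. Moreover $r_\alpha X=0$ for all $\alpha\in X_F$ exactly when $\rho$ is nilpotent on $X$.

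Let $\Sigma=\Spc(\Sp)$, which is the chain $0\leadsto1\leadsto\cdots\leadsto\infty$ \cite{HS}. With $K(0)=H\Q$ and $K(\infty)=H\Fp$, we get a spectral map
\[
P:X_F^*\times\Sigma\to\Spc(\A(F)),\qquad P(\alpha,n)=\{X: K(n)_*(r_\alpha X)=0\}.
\]

The other primes come from motives. Modules over $H\Z$ are Voevodsky's motives \cite{HKO}, and Artin motives are bounded complexes of permutation modules up to homotopy \cite{Vo1}. Reducing modulo $p$ gives a tensor functor
\[
M:\A(F)\to\K(G):=K^b(\operatorname{perm}(G;\Fp))^\natural ,
\]
which takes $S^V$ to its reduced cellular chain complex. For a closed pro-$p$ subgroup $K\le G$, the modular fixed point functor $\Psi^K:\K(G)\to\K(N_GK/K)$ sends $\Fp[X]$ to $\Fp[X^K]$. A homogeneous prime $\pp$ of $H^*(N_GK/K;\Fp)$ defines a prime of the bounded derived category of $N_GK/K$. Its preimage under $\Psi^K$ is denoted $\mathcal P(K,\pp)$.

\begin{thm}[Balmer--Gallauer, \cite{BG1,BG2}]\label{thm:bg}\leavevmode
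\begin{enumerate}
\item Every prime of $\K(G)$ is $\mathcal P(K,\pp)$ for a pair which is unique up to conjugacy. The maps on spectra induced by restriction preserve $K$, and those induced by inflation replace $K$ by its image. The space $\Spc(\K(G))$ is the limit of the spaces $\Spc(\K(\Gamma))$ over the finite quotients $\Gamma$ of $G$.
\item If $N$ is a normal $p$-subgroup of a finite group $\Gamma$, then $\Psi^N$ induces a section of $\Spc(\K(\Gamma))\to\Spc(\K(\Gamma/N))$. Its image consists of the primes with $K\supseteq N$.
\item If $\Gamma$ is an elementary abelian $p$-group and $x\not\leadsto y$ in $\Spc(\K(\Gamma))$, then some homogeneous polynomial in the Euler classes and orientation classes of the complex characters of $\Gamma$ vanishes at $x$ but not at $y$.\footnote{This restates the theorem of \cite{BG1} that the comparison map to the spectrum of twisted cohomology is an open immersion. For odd $p$ that ring is generated by the classes named together with nilpotent elements. For $p=2$ the classes named are the squares of its generators.}
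\end{enumerate}
\end{thm}

Let $\mathcal W\subseteq\Spc(\K(G))$ be the set of primes $\mathcal P(K,\pp)$ with $K$ infinite, and put $Q(K,\pp)=M^{-1}\mathcal P(K,\pp)$. We can now state our results.

\begin{thm}\label{main}
For every field $F$ of characteristic different from $p$,
\[
\Spc(\A(F))=\{P(\alpha,n):\alpha\in X_F^*,\ 0\le n\le\infty\}\amalg\{Q(K,\pp):\mathcal P(K,\pp)\in\mathcal W\},
\]
with no repetitions. The specializations are exactly the following:
\begin{enumerate}
\item $P(\alpha,m)\leadsto P(\alpha,n)$ for $m\le n$;
\item $P(\alpha,m)\leadsto P(*,n)$ for $p=2$, $\alpha\in X_F$ and $m+1\le n$, where $\infty+1=\infty$;
\item $Q(K,\pp)\leadsto Q(K',\pp')$ whenever $\mathcal P(K,\pp)\leadsto\mathcal P(K',\pp')$.
\end{enumerate}
A subset is closed (respectively, Thomason) if and only if it is stable under specialization and its preimages in $X_F^*\times\Sigma$ and in $\Spc(\K(G))$ are closed (respectively, Thomason).
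\end{thm}

Thomason subsets correspond bijectively to thick tensor ideals \cite{Ba05}, so this is the classification we are after.

\begin{thm}\label{nilpotence}
A map $f$ in $\A(F)$ is $\otimes$-nilpotent if and only if $M(f)$ and all the maps $r_\alpha(f)$, $\alpha\in X_F^*$, are $\otimes$-nilpotent.
\end{thm}

\section{Prime Ideals of $\A(F)$}\label{sec:spec}

We cut the spectrum into two pieces using the thick ideal
\[
\J(F)=\{Y\in\A(F): Y_{F_\alpha}=0\text{ for all }\alpha\in X_F^*\}.
\]
By continuity and Bachmann's theorem, $Y\in\J(F)$ exactly when $Y$ dies over a finite separable extension and $\rho$ is nilpotent on $Y$. So $\J$ is stable under duals, base change and transfers, and it satisfies continuity.

Call a prime of $\A(L)$ or of $\K(G_L)$ \emph{primitive} if it contains the object attached to every finite separable extension $E\neq L$. For a finite group we use the same word for primes containing all nontrivial orbits. The first step is to see which fields carry primitive primes.

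\begin{lem}\label{lem:primitive}
Every prime of $\A(F)$, or of $\K(G)$, is the image of a primitive prime over some separable algebraic extension $L/F$. If $\A(L)$ has a primitive prime $P$, then either $L$ is separably closed, or $L$ is real closed, or $G_L$ is an infinite pro-$p$ group and $p$ vanishes at $P$.
\end{lem}

\begin{proof}
By continuity and Zorn's lemma, there is a maximal pair consisting of an extension $L$ and a prime over $L$ lying above the given one. This prime is primitive, since a prime in $\supp(E_+)$ lifts to $E$.

By Morel's theorem \cite{Mo}, the endomorphism ring of $\one\in\A(L)$ is $GW(L)_{(p)}$. The elements vanishing at $P$ form a prime ideal $\mathfrak q$. If $E\neq L$ and $\phi\in GW(E)$, the transfer of $\phi$ factors through $E_+\in P$, so it lies in $\mathfrak q$. This transfer is the Scharlau transfer along the trace \cite{Ho}. By Lorenz--Leicht \cite{LL}, which is the degree zero part of \cite{Th}, $\mathfrak q$ is the kernel of the rank or of a signature, taken in $\Z_{(p)}$ or in $\Fp$.\footnote{In characteristic $2$ we simply have $GW(L)_{(p)}=\Z_{(p)}$.} Signatures agree with the rank modulo $2$.

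Suppose $\mathfrak q$ comes from the signature at $\alpha$ and $2\notin\mathfrak q$. If $\alpha$ extended to an ordering $\beta$ of a finite extension $E\neq L$, we could choose a Pfister form over $E$ with signature $2^k$ at $\beta$ and $0$ at the finitely many other extensions of $\alpha$. Its transfer would have signature $2^k$ at $\alpha$, which is impossible. So $L$ is real closed.

Otherwise $\mathfrak q$ comes from the rank, and it contains the degree of every $E\neq L$. If $p\notin\mathfrak q$, there is no such $E$. If $p\in\mathfrak q$, then $G_L$ is a pro-$p$ group by Sylow's theorem. By Artin--Schreier it is infinite unless $L$ is separably closed or real closed.
\end{proof}

In particular, $p$ vanishes on the support of every $Y\in\J(F)$. So $p$ is nilpotent on $Y$.

\subsection{The slice filtration on $\J$}\label{subsec:slices}

Write $f_j$ and $s_j$ for the effective covers and slices of the sphere. Call $F$ \emph{small} if it is algebraic over a finitely generated field. Then $c=\cd_pF(\sqrt{-1})$ is finite, and we put $q=\max(c,1)$. If $F$ is also nonreal, then it has finite cohomological dimension and $\cd_pF=c$. We need the following facts.

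\begin{itemize}
\item[(S1)] The slice tower is multiplicative \cite{GRSO}, and $s_0=H\Z$. For $j>0$, $s_j$ is a finite sum of spectra $\Sigma^{a,j}HA$ with $A$ a finite abelian $p$-group and $j\le a\le 2j$ \cite[Theorem 2.12]{RSO}.
\item[(S2)] If $F$ has finite cohomological dimension and $X\in\A(F)$, then the inverse system $([X,f_j])_j$ is pro-zero \cite{Le1}.
\item[(S3)] If $\cd_pF(\sqrt{-1})<\infty$, then $(\lim_jf_j)/(p,\rho)$ has trivial bigraded homotopy groups over every finite extension of $F$ \cite[\S5]{BEO}.
\item[(S4)] For a field $E$, the group $H^{a,j}(E;\Fp)$ is $H^a_{\et}(E;\mu_p^{\otimes j})$ if $a\le j$, and is zero otherwise \cite{Vo2}.
\end{itemize}

\begin{lem}\label{lem:vanish}
If $F$ is small and $Y\in\J(F)$, then $[Y,f_q]=0$.
\end{lem}

\begin{proof}
Let $j\ge c$, and let $Z_j$ be the cone of the map from $\Sigma^{0,j}H\Fp$ to the spectrum representing \'etale cohomology with coefficients in $\mu_p^{\otimes j}$. By (S4), $[E_+,\Sigma^aZ_j]$ is $H^a_{\et}(E;\mu_p^{\otimes j})$ for $a>j$ and zero otherwise.

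For odd $p$ these groups all vanish. For $p=2$, multiplication by $\rho$ is a bijection $H^a_{\et}(E;\Z/2)\to H^{a+1}_{\et}(E;\Z/2)$ for $a>c$, by the Gysin sequence of $E(\sqrt{-1})/E$. Hence $\rho:[Y,\Sigma^aZ_j]\to[Y,\Sigma^{a+1}Z_{j+1}]$ is bijective for all $a$ and all $j\geq c$. As $\rho$ is nilpotent on $Y$, these groups vanish too.

The object $Y$ dies over a finite separable extension, so it has no \'etale cohomology. Thus $Y$ has no mod $p$ motivic cohomology in weights $j\ge c$, and (S1) gives $[Y,\Sigma^*s_j]=0$ for $j\ge q$. Finally $[Y,\Sigma^*\lim_jf_j]=0$ by (S3), because $p$ and $\rho$ are nilpotent on $Y$.
\end{proof}

\begin{lem}\label{lem:power}
Let $\Lambda\in\A(F)$ be invertible, let $u:\Lambda\to H\Z$ be a map, and let $j\geq 1$. Then some power $u^n:\Lambda^{\otimes n}\to H\Z$ lifts to $\one/f_j$.
\end{lem}

\begin{proof}
After squaring $u$ we may assume that the symmetry of $\Lambda\otimes\Lambda$ is the identity. Then $u$ is central in the multiplicative spectral sequence with $E_1=\bigoplus_{n\geq 0}[\Sigma^*\Lambda^{\otimes n},s_*]$. Suppose that a power $w$ of $u$ survives to $E_r$, and choose $N>0$ which kills $s_r$. Then $d_r(w^N)=Nw^{N-1}d_r(w)=0$. By induction a power of $u$ survives to $E_j$, and this means that it lifts.
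\end{proof}

By an \emph{integral class} we mean a chain map $u:\Z[d]\to\widetilde C_*(S^V)$ of complexes of permutation modules, where $V$ is a representation of a finite quotient of $G$. Such a class gives a map $S^{d-V}\to H\Z$ and, modulo $p$, a map between invertible objects of $\K(G)$.

\begin{lem}\label{lem:control}
Let $F$ be arbitrary and let $Y\in\J(F)$.
\begin{enumerate}
\item If $f$ is a map in $\A(F)$ with $M(f)=0$, then $f$ is nilpotent on $Y$.
\item For every integral class $u$ there is an object $Y'\in\J(F)$ such that $\supp(MY')$ is the set of points of $\supp(MY)$ at which $u$ vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
By continuity we may assume that $F$ is finitely generated.

For (1), duality lets us assume that $f$ has the form $\one\to X$. Its Hurewicz image $\one\to X\otimes H\Z$ is divisible by $p$. Choose $k$ such that $p^k$ kills $Y$, and let
\[
g=f^{\otimes k}\otimes\operatorname{coev}_Y:\one\longrightarrow X'=X^{\otimes k}\otimes Y\otimes Y^\vee .
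\]
The Hurewicz image of $g$ is zero, so $g$ lifts to $X'\otimes f_1$. Therefore $g^{\otimes q}$ lifts to $X'^{\otimes q}\otimes f_q$, and it is zero by Lemma \ref{lem:vanish}. So $f$ is nilpotent on $Y^{\otimes q}$, and hence on $Y$.

For (2), put $\Lambda=S^{d-V}$ and lift $u^n$ to $\one/f_q$ by Lemma \ref{lem:power}. The resulting map $Y\otimes\Lambda^{\otimes n}\to Y\otimes\one/f_q$ lifts to $Y$, since the obstruction lies in $[Y^\vee\otimes Y\otimes\Lambda^{\otimes n},\Sigma f_q]=0$. The lift has motive $\mathrm{id}\otimes u^n$. Take $Y'$ to be its cone.
\end{proof}

\subsection{Determination of $\Spc(\A(F)/\J(F))$}\label{subsec:closed}

So far $\J(F)$ might be zero. To show that it is large, we need two facts about finite groups. The first is that
\begin{equation}\label{eq:frattini}
\text{if $\Gamma$ is a $p$-group and $\mathcal P(K,\pp)$ is primitive, then $K\supseteq\Frat(\Gamma)$,}
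\end{equation}
where $\Frat$ is the Frattini subgroup. Indeed, by Quillen's theorem $\pp$ comes from an elementary abelian subgroup $H/K$ of $N_\Gamma K/K$. Then $\mathcal P(K,\pp)$ comes from $H$, and primitivity forces $H=\Gamma$. The second fact supplies integral classes.

\begin{lem}\label{lem:cycles}
Let $K$ be a $p$-subgroup of a finite group $\Gamma$, and let $V=\mathbb C[\Gamma]$. There is an integral class $u_K:\Z[d]\to\widetilde C_*(S^V)$, with $d=\dim_{\mathbb R}V^K$, such that $\Psi^K(u_K)$ is a quasi-isomorphism and $\Psi^{K'}(u_K)=0$ for every $p$-subgroup $K'$ not subconjugate to $K$.
\end{lem}

\begin{proof}
Triangulate $S^V$ equivariantly, so that the stabilizer of each simplex fixes it pointwise. Let $u_K$ be the sum of the fundamental cycles of the spheres $S^{V^{K_1}}$, with their complex orientations, where $K_1$ runs over the conjugates of $K$. This is an invariant cycle.

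The functor $\Psi^{K'}$ retains exactly those simplices of the cycle which $K'$ fixes. A $d$-simplex of $S^{V^{K_1}}$ is fixed by $K'$ if and only if $K'$ acts trivially on $V^{K_1}$, that is, if and only if $K'\le K_1$. This proves the second claim. For $K'=K$, what remains is the fundamental cycle of $S^{V^K}$.
\end{proof}

\begin{lem}\label{lem:enough}
Let $L/F$ be a separable algebraic extension such that $G_L$ is an infinite pro-$p$ group. There is an object $Y\in\J(F)$ such that $Y_L$ lies in no primitive prime of $\A(L)$.
\end{lem}

\begin{proof}
We construct a map $v$ between representation spheres over $F$ with $\cone(v)\in\J(F)$, and a representation $W$ of $G_L$ without nonzero fixed vectors, such that
\begin{equation}\label{eq:nil}
a_W\otimes v_L^{\otimes m}=0\quad\text{for some }m.
\end{equation}
This suffices. The cone of $a_W$ is built from nontrivial orbits, so $a_W$ vanishes at no primitive prime, and hence $v_L$ vanishes at all of them.

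The image of $G_L$ in $G_{F_0}$ is infinite for some finitely generated subfield $F_0\subseteq F$, since otherwise all these images, and so $G_L$, would have order at most $2$. A solution for $F_0$ and the fixed field of this image gives a solution for $F$ and $L$. So we assume that $F$ is finitely generated.

\emph{Suppose first that $F$ is nonreal.} By Artin--Schreier, $G_L$ is not elementary abelian. Choose a finite quotient $\Gamma$ of $G$ in which the image $H$ of $G_L$ has $\Frat(H)\neq1$. Let $V=\mathbb C[\Gamma]$, let $u=u_1$ be the class of Lemma \ref{lem:cycles} for the trivial subgroup, and put $\Lambda=S^{d-V}$.

By Lemma \ref{lem:power}, some $u^n$ lifts to $\one/f_q$. Since $u$ is a quasi-isomorphism, (S4) gives
\[
[\Lambda^{\otimes n},\Sigma^{a+1,j}H\Fp]=H^{a+1}_{\et}(F;\mu_p^{\otimes j})=0\qquad\text{for }a\ge j\ge q .
\]
So $[\Lambda^{\otimes n},\Sigma s_j]=0$ for $j\geq q$ by (S1), and then $[\Lambda^{\otimes n},\Sigma f_q]=0$ by (S2). Thus $u^n$ lifts to a map $v:S^{nd}\to S^{nV}$ in $\A(F)$. It has degree one over $\overline F$, so $\cone(v)\in\J(F)$.

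We now work over $L$, which is small and nonreal. Let $W_0$ be the reduced complex regular representation of $H$, and let $R=\operatorname{colim}_kS^{kW_0}$. This is an idempotent algebra, and $S^{V}\otimes R\simeq\Sigma^{d_0}R$, where $d_0=\dim_{\mathbb R} V^H<d$. Write $\pi_i$ for $[\Sigma^i\one,-]$, and take $q$ to be the constant belonging to $L$.

By Lemma \ref{lem:vanish}, $\pi_*(\cone(v)\otimes f_q\otimes R)=0$. So $\pi_*(f_q\otimes R)$ is periodic, with period $n(d-d_0)\neq0$. It is also bounded below, by (S1) and Morel's connectivity theorem \cite{Mo}. Therefore
\[
\pi_*(f_q\otimes R)=0 .
\]

The class $a_{W_0}$ vanishes at every prime of $\K(H)$ which is not primitive. The class $u$ vanishes at every primitive prime, by \eqref{eq:frattini} and Lemma \ref{lem:cycles}. So $a_{W_0}u$ is nilpotent in $\K(H)$, and a power of $u$ is divisible by $p$ in $\pi_*(H\Z\otimes R)$. But $p=0$ in this ring, because $p$ is the transfer of $1$ from a subgroup of index $p$ in $H$, over which $R$ is zero.

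It follows that a power of $v$, regarded in $\pi_*(R)$, lifts to $\pi_*(f_1\otimes R)$. Its $q$-th power lifts to $\pi_*(f_q\otimes R)=0$. By compactness of the sphere, \eqref{eq:nil} holds with $W$ a multiple of $W_0$.

\emph{Now suppose that $F$ is real.} Put $F'=F(\sqrt{-1})$ and $L'=L(\sqrt{-1})$, and let $v'$ and $W'$ solve the problem for $L'/F'$. We use the norm $N=N_{F'/F}$ of \cite{BH}. It is symmetric monoidal, commutes with base change, and preserves zero maps, and it sends $a_U$ to $a_{\Ind U}$. The norm of an integer $k$ has rank $k^2$ and all signatures equal to $k$. It is therefore a unit of $GW(F)_{(p)}$ when $p\nmid k$, so $N$ is defined on $p$-local maps.

Put $v=N(v')$. Over each $F_\alpha$, $\alpha\in X_F^*$, this is a norm or a tensor product of isomorphisms. Hence $\cone(v)\in\J(F)$. If $L'=L$, then $v'_L$ is a tensor factor of $v_L$ and we take $W=W'$. Otherwise, applying $N_{L'/L}$ to the relation \eqref{eq:nil} for $v'$ gives the relation for $v$, with $W=\Ind W'$.
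\end{proof}

\begin{thm}\label{thm:tame}
The primes containing $\J(F)$ are the $P(\alpha,n)$. They are distinct, and their only specializations in $\Spc(\A(F))$ are those listed in parts \textup{(1)} and \textup{(2)} of Theorem \ref{main}.
\end{thm}

\begin{proof}
Each $P(\alpha,n)$ contains $\J(F)$. Conversely, by Lemmas \ref{lem:primitive} and \ref{lem:enough}, a prime containing $\J(F)$ comes from some $F_\alpha$. By Lemma \ref{lem:closed} and \cite{HS,BS}, the primes coming from $F_\alpha$ are the $P(*,n)$ and the $P(\alpha,n)$.

For $\alpha\in X_F$, the extension $F(\sqrt{-1})/F$ gives a functor $\Sp^{C_2}\to\A(F)$ whose composite with base change to $F_\alpha$ is an equivalence. So $\Spc(\Sp^{C_2})\to\Spc(\A(F))$ is an embedding. The same argument applies to $\Sp$ and $\alpha=*$. The specializations in $\Spc(\Sp^{C_2})$ are those in (1) and (2), by \cite{BS}.

By continuity, the image of this embedding is the intersection of the closed sets $\supp(E_+)$, taken over the finite separable extensions $E\subseteq F_\alpha$. In particular it is closed. If $\beta\neq\alpha$ is another ordering, choose $a\in F$ positive at $\alpha$ and negative at $\beta$. Then $r_\beta F(\sqrt a)_+=0$, so no $P(\beta,n)$ lies in the image.
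\end{proof}

\subsection{Determination of $\supp(\J(F))$}\label{subsec:supp}

The remaining primes form the set $\supp(\J(F))$, the union of the supports of the objects of $\J(F)$. We first find its preimage in $\Spc(\K(G))$.

\begin{lem}\label{lem:W}
A prime $x$ of $\K(G)$ lies in $\supp(MY)$ for some $Y\in\J(F)$ if and only if $x\in\mathcal W$. In that case $x$ is the image of a primitive prime over a field $L$ with $G_L$ an infinite pro-$p$ group.
\end{lem}

\begin{proof}
Write $x$ as the image of a primitive prime $x'=\mathcal P(K,\pp)$ over $L$. Then $M^{-1}(x')$ is primitive, so Lemma \ref{lem:primitive} applies to $L$. If $L$ is separably closed or real closed, then $K$ is finite and $x$ contains $M\J(F)$.

Otherwise Lemma \ref{lem:enough} provides the object $Y$. Applying \eqref{eq:frattini} to the finite quotients of $G_L$ gives $K\supseteq\Frat(G_L)$. This subgroup is infinite. If it were finite, it would meet the infinite torsion-free group $G_{L(\sqrt{-1})}$ trivially, and that group would embed in an elementary abelian one.
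\end{proof}

Next we show that $\J(F)$ has enough objects to recover the specialization order on $\mathcal W$.

\begin{lem}\label{lem:separate}
Let $x\in\mathcal W$ and $y\in\Spc(\K(G))$, with $x\not\leadsto y$. There is an object $X\in\J(F)$ such that $\supp(MX)$ contains $x$ but not $y$.
\end{lem}

\begin{proof}
Suppose first that $G$ is a pro-$p$ group and $x$ is primitive. By Lemmas \ref{lem:W} and \ref{lem:control}(2), it is enough to find an integral class which vanishes at $x$ but not at $y$. By Theorem \ref{thm:bg}(1) we may replace $G$ by a finite quotient $\Gamma$ in which we still have $x\not\leadsto y$. Let $K_x$ and $K_y$ be the subgroups belonging to $x$ and $y$. Then $K_x\supseteq\Frat(\Gamma)$ by \eqref{eq:frattini}.

If $K_y\not\supseteq\Frat(\Gamma)$, then $K_x$ is not subconjugate to $K_y$, because $\Frat(\Gamma)$ is normal. So the class $u_{K_y}$ of Lemma \ref{lem:cycles} works.

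If $K_y\supseteq\Frat(\Gamma)$, then both points lie in the image of the section in Theorem \ref{thm:bg}(2), for $N=\Frat(\Gamma)$. So their images $\bar x,\bar y$ over the elementary abelian group $\Gamma/\Frat(\Gamma)$ satisfy $\bar x\not\leadsto\bar y$. Theorem \ref{thm:bg}(3) gives a polynomial which separates them. Lifting its coefficients to $\Z$ gives an integral class.

In general, choose a primitive lift $x'$ of $x$ over a field $L$ as in Lemma \ref{lem:W}. No point of the fiber over $y$ in $\Spc(\K(G_L))$ is a specialization of $x'$. By the first case and compactness of the fiber, a finite tensor product $X'$ of objects of $\J(L)$ has $\supp(MX')$ containing $x'$ and missing the fiber. (If the fiber is empty, use Lemma \ref{lem:enough}.)

By continuity and compactness, $X'$ descends to an object $X_E\in\J(E)$, for some finite subextension $E$ of $L/F$, such that $\supp(MX_E)$ misses the fiber over $y$ in $\Spc(\K(G_E))$. Put $X=\tr_{E/F}X_E$. The support of $MX$ is the image of the support of $MX_E$ \cite[Theorem 3.4]{Ba16}, so it contains $x$ but not $y$.
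\end{proof}

\begin{thm}\label{thm:wild}
The map $\Spc(M)$ restricts to a bijection $\mathcal W\to\supp(\J(F))$ which preserves and reflects specialization.
\end{thm}

\begin{proof}
By Lemma \ref{lem:W}, $\mathcal W$ is the preimage of $\supp(\J(F))$. The map preserves specialization because it is continuous. It reflects specialization by Lemma \ref{lem:separate}, and so it is injective.

Let $P\in\supp(Y)$ with $Y\in\J(F)$, and suppose that $P$ has no preimage. The fiber over $P$ is the intersection of the sets $\supp(Ms)\setminus\supp(Mt)$, for $s\notin P$ and $t\in P$. By compactness one of these sets is empty, so $Ms$ lies in the thick ideal generated by $Mt$.

Let $\xi$ be the map to $\one$ from the fiber of $\one\to t\otimes t^\vee$. Then $\xi\otimes t=0$, so $M(\xi^{\otimes n}\otimes s)=0$ for some $n$. By Lemma \ref{lem:control}(1), $\xi^{\otimes nm}\otimes s^{\otimes m}\otimes Y=0$ for some $m$. But $\xi$ is an isomorphism in $\A(F)/P$. Hence $s^{\otimes m}\otimes Y\in P$, a contradiction.
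\end{proof}

\subsection{Determination of $\Spc(\A(F))$}\label{subsec:all}

We can now put the two pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{thm:tame} and \ref{thm:wild} list the points. They also list the specializations, because $\supp(\J(F))$ is a union of closed sets.

In particular, the spectral map
\[
(X_F^*\times\Sigma)\amalg\Spc(\K(G))\longrightarrow\Spc(\A(F))
\]
is surjective. It is a quotient map for the constructible topologies, which are compact and Hausdorff. A subset of a spectral space is closed exactly when it is stable under specialization and closed in the constructible topology. It is Thomason exactly when it is stable under specialization and open in the constructible topology. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilpotence}]
Suppose that $M(f)$ and all $r_\alpha(f)$ are nilpotent, but $f$ is not. By continuity and Zorn's lemma there is a maximal separable algebraic extension $L$ over which $f$ is not nilpotent. The objects on which $f_L$ is nilpotent form a proper thick ideal. It contains $E_+$ for every $E\neq L$, so it lies in a primitive prime $P$. It also contains $\J(L)$, by Lemma \ref{lem:control}(1) applied to a power of $f$.

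By Lemmas \ref{lem:primitive} and \ref{lem:enough}, $L$ is separably closed or real closed. In $\Sp^{C_2}$, a map is nilpotent when its underlying map and its geometric fixed points are \cite{BS}. So $f_L$ is nilpotent in either case, a contradiction.
\end{proof}

The inclusion $\A(F)\subseteq\SH(F)^c$ induces a surjection on spectra \cite{Ba18}. Comparing supports therefore gives a criterion in the whole compact category.

\begin{cor}
Let $X,Y\in\A(F)$. Then $X$ lies in the thick tensor ideal of $\SH(F)^c$ generated by $Y$ if and only if $MX$ lies in the thick tensor ideal of $\K(G)$ generated by $MY$ and, for every $\alpha\in X_F^*$, the type of $r_\alpha X$ is at least the type of $r_\alpha Y$.
\end{cor}

Here is the Hasse diagram for $p=2$, with specialization going upward and $\alpha,\beta$ standing for the orderings of $F$. For odd $p$, delete the diagonal lines on the left.
\[
\xymatrixcolsep{.8pc}\xymatrixrowsep{1.2pc}\xymatrix{
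 & P(*,\infty) & & & \bullet & & \bullet & \\
P(\alpha,\infty)\ar@{-}[ur] & P(*,2)\ar@{.}[u] & P(\beta,\infty)\ar@{-}[ul] & & & \bullet\ar@{-}[ul]\ar@{-}[ur] & & \cdots\ar@{-}[ul]\\
P(\alpha,1)\ar@{.}[u]\ar@{-}[ur] & P(*,1)\ar@{-}[u] & P(\beta,1)\ar@{.}[u]\ar@{-}[ul] & & & \mathcal W & & \\
P(\alpha,0)\ar@{-}[u]\ar@{-}[ur] & P(*,0)\ar@{-}[u] & P(\beta,0)\ar@{-}[u]\ar@{-}[ul] & & & & &
}
\]

For example, let $F$ be finite. There are no orderings, and by \cite{BG2} the set $\mathcal W$ is an infinite zigzag of points $\mathfrak m_0,\pp_1,\mathfrak m_1,\pp_2,\dots$, with $\pp_i\leadsto\mathfrak m_{i-1}$ and $\pp_i\leadsto\mathfrak m_i$. The spectrum is this zigzag together with one chromatic chain, and both accumulate at $P(*,\infty)$. The thick tensor ideals correspond to the specialization-closed subsets which are cofinite whenever they contain $P(*,\infty)$.

The points $\mathfrak m_0$ and $\pp_1$ both come from primitive primes over the fixed field of the Sylow subgroup $\Z_p\le G$. On a finite $G$-spectrum, each of them tests only the mod $p$ homology of the geometric $\Z_p$-fixed points. So the thick ideal with support $\{\mathfrak m_0\}$ is not generated by finite $G$-spectra.

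\end{document}
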